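\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{claim}{Claim}

\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\OPT}{\mathrm{OPT}}

\title{Inapproximability of Maximal-in-Distributional-Range Mechanisms\\ via Hidden Correlations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A maximal-in-distributional-range (MIDR) mechanism maximizes expected welfare over a fixed set of distributions on allocations. This randomized form of VCG is the main technique for designing truthful-in-expectation combinatorial auctions. It has been open whether it can give a constant approximation with polynomial communication for submodular, XOS or subadditive bidders. We prove that it cannot, for any of the three classes. For XOS and subadditive bidders and $m$ items the optimal ratio is $\Theta(\log m/\log\log m)$, so the mechanism of Dobzinski, Fu and Kleinberg (2010) is optimal. For submodular bidders the ratio is at least $2^{\Omega(\sqrt{\log\log m/\log\log\log m})}$. In all three classes MIDR mechanisms are therefore weaker than known posted-price mechanisms. We also determine the optimal ratio at every fixed level of the MPH hierarchy. The lower bounds hold against communication $2^{m^{1-\epsilon}}$, and all of them follow from one structure theorem.
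\end{abstract}

\section{Introduction}

In a combinatorial auction, $m$ items are divided among $n$ bidders. Bidder $i$ has a private valuation $v_i$ over bundles, and the seller wants an allocation $(A_1,\ldots,A_n)$ of large welfare $\sum_i v_i(A_i)$. If welfare can be maximized exactly, VCG prices make the auction truthful. If it cannot, the standard remedy is to restrict the possible outcomes until exact maximization becomes feasible. A \emph{maximal-in-range} (MIR) mechanism maximizes welfare over a fixed set of allocations. A \emph{maximal-in-distributional-range} (MIDR) mechanism~\cite{DD09} maximizes expected welfare over a fixed set of distributions on allocations, and is truthful in expectation.

The deterministic version is well understood. Daniely, Schapira and Shahaf~\cite{DSS15} used generalizations of the VC dimension to show that communication-efficient MIR mechanisms lose polynomial factors, and Qiu and Weinberg~\cite{QW24} obtained nearly tight bounds. The randomized version is much stronger. It achieves ratio $O(\sqrt m)$ for general valuations~\cite{LS11}, a constant for matroid rank sums~\cite{DRY11}, and $O(\log m/\log\log m)$ for subadditive valuations~\cite{DFK10}. Dobzinski, Fu and Kleinberg~\cite{DFK10} asked whether truthfulness in expectation allows a constant ratio for subadditive bidders, and proposed ruling out MIDR mechanisms as a first step. Lower bounds for MIDR mechanisms are also an open question of~\cite{DSS15}. The known impossibility results restrict the bidders to value queries~\cite{DV11} or bound their computation~\cite{DV12,DFK09}. To our knowledge, no super-constant communication lower bound was known for MIDR mechanisms with submodular, XOS or subadditive bidders.

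Shattering arguments do not carry over to this setting. The range used in~\cite{DFK10} contains a randomly thinned copy of \emph{every} allocation, and yet a linear program optimizes over it. A distributional range can thus be very rich without being hard.

We identify a different obstruction. An efficient MIDR mechanism cannot adapt the bundle of one bidder to the bundles that the others choose from long private lists. It must therefore leave room for the worst overlap among those bundles. This gives a tight lower bound for XOS and subadditive bidders, and a super-constant one for submodular bidders.

\subsection{Sparse Allocations and Implications for Auctions}

Fix an MIDR mechanism with range $\cR$. For a valuation profile $v$ let
\[
h(v)=\sup_{\mu\in\cR}\ \E_{A\sim\mu}\sum_i v_i(A_i).
\]
The mechanism attains $h(v)$ on input $v$. Fix also sets $W_1,\ldots,W_n\subset[m]$ and a rate $p$. A \emph{clause} of bidder $i$ is a subset of $W_i$, and a \emph{table} is a nonempty finite list of clauses. A \emph{random clause} contains each item of $W_i$ independently with probability $p$.

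\begin{definition}[\bf Table rule]
A \textbf{table rule} for a class $\cC$ of valuations declares some tables of each bidder $i$ \textbf{admissible}, and assigns to each admissible table $\cT$ a valuation $f_i^{\cT}\in\cC$ with values in $[0,1]$, so that:
\begin{enumerate}
\item Every one-clause table is admissible. A list of at most $\exp(m/n^4)$ independent random clauses is admissible with probability at least $1-1/m$.
\item If $\cT$ is admissible and $\cT'$ is a nonempty sublist, then $\cT'$ is admissible and $f_i^{\cT'}\le f_i^{\cT}$.
\end{enumerate}
\end{definition}

\begin{definition}[\bf Sparse allocation]
An allocation $A$ is \textbf{$(k,\gamma)$-sparse} for tables $\cT_1,\ldots,\cT_n$ if, for every set $J$ of $k$ bidders and every choice of clauses $T_i\in\cT_i$,
\[
\sum_{i\in J}|A_i\cap T_i|\le(1+\gamma)pm .
\]
\end{definition}

When $W_i=[m]$, this says that any $k$ bidders together receive only one clause's worth of items. Our structure theorem says that an efficient mechanism does no better on random one-clause valuations than sparse allocations do.

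\begin{theorem}\label{thm:main}
There is an absolute constant $c$ for which the following holds. Let $\cC$ be the class of submodular, XOS, subadditive or MPH-$r$ valuations, and consider an $n$-bidder MIDR mechanism for $\cC$ that communicates at most $C$ bits. Let $2\le k\le n$, let $1/p$ and $1/\gamma$ be integers that are at least $2$, and assume that
\[
m\ge\Big(\frac{n}{\gamma p^k}\Big)^{c}\log(mC).
\]
Fix a table rule for $\cC$, a profile $g$ of nonnegative set functions, and $Z\ge0$. Suppose that
\[
\sum_i f_i^{\cT_i}(A_i)\le\sum_i g_i(A_i)+Z
\]
whenever the tables are admissible and $A$ is $(k,\gamma)$-sparse for them. Then, for independent random clauses $T_1,\ldots,T_n$,
\[
\E\,h\big(f_1^{T_1},\ldots,f_n^{T_n}\big)\le h(g)+Z+\gamma .
\]
\end{theorem}

The proof is in Appendix~\ref{apx:main}. We illustrate the theorem with XOS bidders. Take $W_i=[m]$, $k=n$, $g=0$ and $f_i^{\cT}(S)=\max_{T\in\cT}|S\cap T|/m$. Sparse allocations have welfare about $p$. For $p\ll1/n$ the random clauses are nearly disjoint, so the optimum is about $np$. The mechanism therefore loses a factor of about $n$. The size condition allows $n$ to be of order $\log m/\log\log m$.

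Here is why the theorem holds. Give each bidder a table of random clauses. Whichever clause each bidder uses, about $p^nm$ items lie in all the chosen clauses, and each of these items goes to at most one bidder. If the allocation is not sparse, some bidder's bundle is unusually thin on these common items. That bundle is \emph{correlated} with the clauses of the other bidders. We add to his valuation a small submodular bonus for such correlations. As the range is fixed, $h$ increases.

The bidders' valuations now depend on one another. We remove the dependence by letting each bidder merge his valuation with many independent decoys. The mechanism cannot tell whether the original profile is still present among the decoys, since this is set disjointness. So $h$ does not decrease when the original is dropped. We are back at independent random tables, longer than before, with a larger value of $h$. Since $h$ is bounded, at some stage the allocation must be sparse.

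\subsection{Inapproximability Results}

Table~\ref{table} lists our bounds next to earlier results. Appendix~\ref{apx:background} defines the valuation classes and the model.

\begin{table}[h]
\centering\small
\caption{Approximation ratios in the communication model}\label{table}
\medskip
\renewcommand{\arraystretch}{1.5}
\begin{tabular}{|l|c|c|c|c|}
\hline
 & \textbf{Algorithms} & \textbf{Posted prices} & \textbf{MIDR, upper} & \textbf{MIDR, lower [new]}\\
\hline
\textbf{Submodular} & $O(1)$ \cite{Fei09} & $O(\log\log m)$ \cite{RS26} & $O(\lambda)$ \cite{DFK10} & $2^{\Omega\left(\sqrt{\frac{\log\log m}{\log\log\log m}}\right)}$\\
\hline
\textbf{XOS} & $O(1)$ \cite{Fei09} & $O(\log\log m)$ \cite{RS26} & $O(\lambda)$ \cite{DFK10} & $\Omega(\lambda)$\\
\hline
\textbf{Subadditive} & $2$ \cite{Fei09} & $O((\log\log m)^3)$ \cite{AKS21} & $O(\lambda)$ \cite{DFK10} & $\Omega(\lambda)$\\
\hline
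\textbf{MPH-$r$, $r$ fixed} & $r+1$ \cite{FFI15} & -- & $O(\lambda^r)$ \cite{DFK10,ABDR12} & $\Omega(\lambda^r)$\\
\hline
\end{tabular}

\medskip
\parbox{0.95\textwidth}{\emph{Here $\lambda=\log m/\log\log m$. Upper bounds use polynomial communication. Lower bounds hold for communication $2^{m^{1-\epsilon}}$, for every fixed $\epsilon>0$, and need only polylogarithmically many bidders. The upper bound for MPH-$r$ is an immediate extension of the cited mechanisms; see Appendix~\ref{apx:upper}.}}
\end{table}

\noindent{\bf XOS and subadditive bidders.} The optimal ratio of an MIDR mechanism is $\Theta(\min\{n,\lambda\})$. For $n=o(\lambda)$ we prove the sharper bound $(1-o(1))n$. In that regime no efficient MIDR mechanism improves asymptotically on selling all the items as one bundle, even by a constant factor. For large $n$, MIDR mechanisms are exponentially worse than universally truthful posted-price mechanisms, although they satisfy a weaker notion of truthfulness.

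\medskip\noindent{\bf Submodular bidders.} No efficient MIDR mechanism has a constant ratio. Our bound exceeds every power of $\log\log m$, so it too separates MIDR mechanisms from posted prices.

\medskip\noindent{\bf Bidders with complements.} For every fixed $r$ the optimal ratio for MPH-$r$ valuations is $\Theta(\min\{n,\lambda^r\})$. For a suitable $r=\Theta(\log m)$ the ratio is $m^{\Omega(1)}$, while algorithms achieve $O(\log m)$.

\medskip\noindent{\bf What we do not prove.} Our bounds apply to MIDR mechanisms only. We do not decide whether some other truthful-in-expectation mechanism has a constant ratio, and we do not settle the questions of~\cite{DSS15} about deterministic mechanisms. Our bound for submodular bidders does not match the known upper bound.

\medskip\noindent{\bf Earlier ideas that we use.} Hiding one planted instance among many, by reduction from multiparty disjointness, goes back to Nisan~\cite{Nis02} and was applied to XOS bidders in~\cite{DNS10}. Encoding a hard problem as a perturbation of a concave function appears in~\cite{NS06}, and hidden bumps in submodular functions appear in~\cite{MSV08,DV13}. Our level-by-level amplification for submodular bidders follows the plan of Dughmi and Vondr\'ak~\cite{DV11} for value queries. The stopping argument is an energy increment, as in proofs of regularity lemmas~\cite{FK99}. The new step is to use the bidders' valuations as detectors of correlation, and to alternate detection with hiding.

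\subsection{Organization}

Section~\ref{sec:tools} develops the three tools behind Theorem~\ref{thm:main}. Section~\ref{sec:xos} applies the theorem to XOS, subadditive and MPH valuations, and Section~\ref{sec:submodular} applies it to submodular valuations. The appendix contains the proof of Theorem~\ref{thm:main}, background, the matching mechanism, and open questions.

\section{Correlation vs.\ Communication}\label{sec:tools}

We show that uncorrelated allocations are sparse, that a submodular valuation can reward correlations, and that dependence between valuations can be hidden. For $\varphi\in\mathbb{R}^m$ and $S\subset[m]$ we write $\varphi(S)=\sum_{e\in S}\varphi(e)$. Products of vectors are taken coordinatewise. Throughout,
\[
B=(1+1/p)^k,\qquad \theta=\frac{\gamma}{3kB}.
\]

\subsection{Uncorrelated Allocations}

\begin{definition}[\bf Tests]\label{def:test}
Fix tables $\cT_1,\ldots,\cT_n$. A \textbf{selection} $\sigma$ is a nonempty set $Q$ of at most $k$ bidders together with a clause $T_j\in\cT_j$ for each $j\in Q$. Put
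\[
\xi_\sigma=\prod_{j\in Q}\big(\one_{T_j}-p\one_{W_j}\big)\in[-1,1]^m .
\]
If $Q\ne\{i\}$, the vector $\one_{W_i}\xi_\sigma$ is a \textbf{test} of bidder $i$. The tables are \textbf{balanced} if $\xi_\sigma([m])\le\theta m$ for every selection $\sigma$.
\end{definition}

\begin{lemma}\label{lem:sparse}
Suppose that the tables are balanced, and that $|\varphi(A_i)|\le2\theta m$ for every bidder $i$ and every test $\varphi$ of $i$. Then $A$ is $(k,\gamma)$-sparse.
\end{lemma}

\begin{proof}
Fix a set $J$ of $k$ bidders and clauses $T_j\in\cT_j$ for $j\in J$. Let $\xi_j=\one_{T_j}-p\one_{W_j}$ and
\[
G=\prod_{j\in J}(1+\xi_j/p)=\sum_{Q\subset J}p^{-|Q|}\prod_{j\in Q}\xi_j .
\]
The factor $1+\xi_j/p$ equals $\one_{T_j}/p$ on $W_j$ and equals $1$ elsewhere, so $G\ge0$. The coefficients $p^{-|Q|}$ sum to $B$, so balance gives $G([m])\le m+B\theta m$.

Let $i\in J$ and multiply the expansion by $\one_{W_i}$. The terms $Q=\emptyset$ and $Q=\{i\}$ add up to $\one_{T_i}/p$. Every other term is $p^{-|Q|}$ times a test of $i$. Hence
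\[
G(A_i\cap W_i)\ge|A_i\cap T_i|/p-2B\theta m .
\]
The sets $A_i$ are disjoint and $G\ge0$. Summing over $i\in J$ gives
\[
\frac1p\sum_{i\in J}|A_i\cap T_i|\le m+(2k+1)B\theta m\le(1+\gamma)m.\qedhere
\]
\end{proof}

\subsection{Rewarding Correlations}

\begin{definition}[\bf Probe]
A finite list $\Phi$ of vectors in $[-1,1]^m$ is \textbf{incoherent} if $|\langle\varphi,\varphi'\rangle|\le\theta^2m/2$ for any two different entries. With $\psi(z)=\max\{|z|-1,0\}^2$, the \textbf{probe} of $\Phi$ is
\[
\rho_\Phi(S)=3\frac{|S|}{m}-\Big(\frac{|S|}{m}\Big)^2+\frac{\theta^4}{4}\sum_{\varphi\in\Phi}\psi\Big(\frac{\varphi(S)}{\theta m}\Big).
\]
\end{definition}

Adding a vector $\varphi$ to $\Phi$ never decreases the probe, and increases it by at least $\theta^4/4$ on every set $S$ with $|\varphi(S)|\ge2\theta m$. The point of the next lemma is that the length of $\Phi$ plays no role.

\begin{lemma}\label{lem:probe}
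If $\Phi$ is incoherent, then $\rho_\Phi$ is a submodular valuation with values in $[0,3]$.
\end{lemma}

\begin{proof}
Extend $\rho_\Phi$ to $y\in[0,1]^m$ by replacing $|S|$ with $\sum_ey_e$ and $\varphi(S)$ with $\langle\varphi,y\rangle$. Call $\varphi$ active at $y$ if $|\langle\varphi,y\rangle|>\theta m$. Suppose that $a\ge1$ entries are active. Add them with suitable signs and apply Cauchy--Schwarz:
\[
(a\theta m)^2<\|y\|_2^2\,\Big\|\sum\pm\varphi\Big\|_2^2\le m\big(am+a^2\theta^2m/2\big).
\]
Thus $a<2/\theta^2$.

The argument of $\psi$ has absolute value at most $1/\theta$. On that range $\psi\le1/\theta^2$, $|\psi'|\le2/\theta$, and $|\psi''|\le2$ where it exists. Only active entries contribute. So the last term of $\rho_\Phi$ is at most $1/2$, its first partial derivatives are at most $1/m$ in absolute value, and its second partial derivatives are at most $1/m^2$. The first two terms sum to a value in $[0,2]$, with first partial derivatives at least $1/m$ and second partial derivatives $-2/m^2$. Each partial derivative of $\rho_\Phi$ is continuous and piecewise linear, and we have shown that it is nonnegative and nonincreasing in every coordinate. Hence $\rho_\Phi$ is monotone and submodular on sets. Finally, $\rho_\Phi(\emptyset)=0$.
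\end{proof}

\subsection{Hiding Correlations}

In \emph{multiparty disjointness}, $n$ players hold sets $X_1,\ldots,X_n\subset[D]$. Either the sets are pairwise disjoint, or they have one common element and are otherwise disjoint. Every randomized blackboard protocol that distinguishes the two cases with error at most $1/3$ communicates $\Omega(D/n^2)$ bits~\cite{BJKS04}. Public coins save at most an additive $O(\log(nD))$ bits~\cite{New91}. We set $D=\lceil Km^8C\rceil$, where $K$ is a large absolute constant.

\begin{lemma}\label{lem:hide}
Consider an MIDR mechanism for $\cC$ with $n\le m$ bidders that communicates at most $C$ bits. For each $i$, let $u_i$ map finite lists to valuations in $\cC$ with values in $[0,2]$. Let $R_1,\ldots,R_n$ be jointly distributed random lists. Let $R_i'$ be the concatenation of $D$ independent copies of $R_i$, with $R_1',\ldots,R_n'$ independent. Suppose that for each $i$, with probability at least $1-\pi$, the valuation $u_i(R_i')$ is pointwise at least the valuation of each of the $D$ copies. Then
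\[
\E\,h\big(u_1(R_1'),\ldots,u_n(R_n')\big)\ge\E\,h\big(u_1(R_1),\ldots,u_n(R_n)\big)-2n^2\pi-1/m .
\]
\end{lemma}

\begin{proof}
Denote the two expectations by $H'$ and $H$, and suppose that $H'<H-2n^2\pi-1/m$. We solve disjointness. The players use public coins to draw $D$ independent copies $R^{(1)},\ldots,R^{(D)}$ of the whole profile $(R_1,\ldots,R_n)$. Player $i$ concatenates $D$ lists. The list in position $z$ is $R_i^{(z)}$ if $z\in X_i$, and is a fresh private copy of $R_i$ otherwise. The result is distributed as $R_i'$. The players run the mechanism on the corresponding valuations.

If the sets are pairwise disjoint, the $n$ concatenations are independent and the expected welfare is $H'$. Suppose that $z$ is a common element. With probability at least $1-n\pi$, every valuation dominates $u_i(R_i^{(z)})$. Since $h$ is monotone and at most $2n$, the expected welfare is at least $H-2n^2\pi>H'+1/m$.

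The players repeat this experiment $O(n^2m^2)$ times. Each time they announce their values up to an error of $1/(10nm)$. By Chebyshev's inequality, the average welfare distinguishes the two cases with probability at least $2/3$. The total communication is $O(n^2m^2(C+n\log m))=O(m^6C)$. As $D/n^2\ge Km^6C$, this is a contradiction for large $K$.
\end{proof}

\section{Inapproximability for XOS and MPH Valuations}\label{sec:xos}

A mechanism for more than $n$ bidders yields one for $n$ bidders, by fixing the other valuations at zero. So we may assume that there are exactly $n$ bidders. Each application of Theorem~\ref{thm:main} has two steps.

\medskip\noindent{\bf Step I: Bounding sparse allocations.} We choose a table rule under which sparse allocations have low welfare. The theorem then bounds $\E h$ on one-clause valuations.

\medskip\noindent{\bf Step II: Bounding the optimum.} Random clauses of a low rate hardly overlap, so $\E\,\OPT$ is large. The approximation ratio is at least $\E\,\OPT/\E h$.

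\medskip
In this section $W_i=[m]$, $g=0$, and every table is admissible.

\begin{theorem}\label{thm:xos}
There is a constant $c_1$ for which the following holds. Let $n$ and $1/\eta$ be integers that are at least $2$, with $(n/\eta)^{c_1n}\log(mC)\le m$. Every MIDR mechanism for at least $n$ XOS bidders that communicates at most $C$ bits has approximation ratio at least $(1-3\eta)n$.
\end{theorem}

\begin{proof}
Take $k=n$, $p=\eta/n$, $\gamma=\eta p$ and $f_i^{\cT}(S)=\max_{T\in\cT}|S\cap T|/m$. Then $n/(\gamma p^k)=(n/\eta)^{n+2}$, so the size condition of Theorem~\ref{thm:main} holds. A sparse allocation has welfare at most $Z=(1+\gamma)p$. Hence
\[
\E h\le(1+\gamma)p+\gamma\le(1+2\eta)p .
\]
An optimal allocation gives every item that lies in some clause to a bidder who wants it, so
\[
\E\,\OPT=1-(1-p)^n\ge(1-\eta/2)np .
\]
The ratio is at least $n(1-\eta/2)/(1+2\eta)\ge(1-3\eta)n$.
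\end{proof}

If $C\le2^{m^{1-\epsilon}}$, the hypothesis holds with $\eta=1/6$ for all $n$ up to a constant multiple of $\epsilon\log m/\log\log m$. XOS valuations are subadditive, so the bound holds for subadditive bidders as well. The proof uses the approximation guarantee only on additive valuations.

\begin{theorem}\label{thm:mph}
There is a constant $c_2$ for which the following holds. Let $r\ge1$ and $k\ge2$ be integers with $k^{c_2rk}\log(mC)\le m$. Every MIDR mechanism for at least $k^r$ MPH-$r$ bidders that communicates at most $C$ bits has approximation ratio at least $(k/40)^r$.
\end{theorem}

\begin{proof}
Take $n=k^r$, $p=1/(2n)$, $\gamma=1/2$ and $s=\lfloor pm\rfloor$. The size condition of Theorem~\ref{thm:main} holds, and we may assume that $pm\ge16$. Let
\[
f_i^{\cT}(S)=\max_{T\in\cT}\,\min\{1,|S\cap T|/s\}^r .
\]
This is the maximum of $(|S\cap T'|/s)^r$ over the subsets $T'$ of clauses with $|T'|\le s$. Expanding the $r$-th power shows that the valuation is MPH-$r$.

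Let $A$ be sparse and write $f_i^{\cT_i}(A_i)=d_i^r$. Any $k$ of the numbers $d_i\in[0,1]$ sum to at most $3pm/(2s)\le2$. So the $k$ largest contribute at most $2$ to the welfare, and each of the others is at most $2/k$. We can therefore take $Z=2+n(2/k)^r=2+2^r$, and Theorem~\ref{thm:main} gives $\E h\le3+2^r$.

Now give each bidder the items that lie in his clause and in no other. Their number is binomial with mean at least $pm/2\ge8$. By Chebyshev's inequality it is at least $s/4$ with probability at least $1/2$. Hence $\E\,\OPT\ge n4^{-r}/2$. The theorem follows because $2\cdot4^r(3+2^r)\le40^r$.
\end{proof}

For fixed $r$ and $C\le2^{m^{1-\epsilon}}$ we can take $k=\Omega(\log m/\log\log m)$. Taking $k=80$ instead gives the ratio $2^r$ for all $r$ up to a constant multiple of $\epsilon\log m$.

\section{Inapproximability for Submodular Valuations}\label{sec:submodular}

A submodular valuation that values many unrelated clauses must also value generic sets. So a table can make its clauses only slightly more valuable than the other subsets of $W_i$. We use Theorem~\ref{thm:main} to show that the mechanism must do slightly better when the sets $W_i$ are larger, and we repeat this argument at many scales.

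\begin{theorem}\label{thm:submodular}
There is a constant $c_3$ for which the following holds. If $n^{c_3n}\log(mC)\le m$, then every MIDR mechanism for at least $n$ submodular bidders that communicates at most $C$ bits has approximation ratio $2^{\Omega(\sqrt{\log n/\log\log n})}$.
\end{theorem}

For $C\le2^{m^{1-\epsilon}}$ we can take $n=\Theta(\log m/\log\log m)$, which gives the bound in Table~\ref{table}. We assume that $n$ is large, and put
\[
j=\lceil2\log_2n\rceil+3,\quad q=\lceil\log_2j\rceil,\quad b=\Big\lceil\sqrt{(\log_2n)/q}\,\Big\rceil,\quad p=2^{-b},\quad\beta=\frac1{576q}.
\]
Then $q\ge3$ and $1/n\le p\le1/16$. Fix a bidder, and write $W$ for his set $W_i$. Call an item \emph{heavy} for $j$ given clauses if it lies in more than half of them. We declare a table admissible if every $j$ of its clauses have at most $m/(2n^2)$ heavy items.

\begin{lemma}\label{lem:admissible}
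A list of at most $\exp(m/n^4)$ independent random clauses is admissible with probability at least $1-1/m$.
\end{lemma}

\begin{proof}
An item is heavy for $j$ given random clauses with probability at most $2^jp^{j/2}\le2^{-j}\le1/(8n^2)$, independently of the other items. The number $X$ of heavy items therefore satisfies $\E e^X\le\exp((e-1)m/(8n^2))$, and so $\Pr[X>m/(2n^2)]\le\exp(-m/(4n^2))$. A union bound gives failure probability at most $\exp(jm/n^4-m/(4n^2))\le1/m$.
\end{proof}

We define the valuation on vectors $y\in[0,1/m]^m$, identifying a set $S$ with $\one_S/m$. Write $z_+=\max\{z,0\}$, and let
\[
u=y(W)+n^{-2},\qquad N=\Big((u/4)^q+\sum_{T\in\cT}\big(y(T)-u/2\big)_+^q\Big)^{1/q},\qquad F=\sqrt u-\frac1n+\frac{N-u/4}{72q\sqrt u}.
\]
Let $F^{\cT}(S)$ be the value of $F$ at $S$, rounded down to a multiple of $m^{-3}$. Adding clauses to $\cT$ can only increase it.

\begin{lemma}\label{lem:bump}
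For an admissible table $\cT$, the function $F^{\cT}$ is a submodular valuation. Moreover, with $Y(S)=\max_{T\in\cT}|S\cap T|/m$,
\[
(1+\beta)\sqrt{Y(S)}-4/n\ \le\ F^{\cT}(S)\ \le\ \sqrt{|S\cap W|/m}+\sqrt{Y(S)} .
\]
\end{lemma}

\begin{proof}
Call a clause $T$ active at $y$ if $y(T)>u/2$. Suppose that $j$ clauses are active. The sum of $y(T)$ over them exceeds $ju/2$. But the items that are not heavy for them contribute at most $j\,y(W)/2$, and the heavy items contribute at most $j/(2n^2)$. This is a contradiction, so fewer than $j$ clauses are active.

Thus $N=(\sum_a(w_a)_+^q)^{1/q}$, where the $w_a$ are affine functions of $y$, at most $j$ of which are positive at any point. Each $w_a$ is at most $u/2$, and its partial derivatives lie in $[-1/2,1/2]$. Since $j^{1/q}\le2$, we have $u/4\le N\le u$. Since $q\ge3$, the function $N$ is twice continuously differentiable, with
\begin{align*}
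\partial_eN&=N^{1-q}\sum_a(w_a)_+^{q-1}\partial_ew_a,\\
\partial_e\partial_fN&=(q-1)\Big(N^{1-q}\sum_a(w_a)_+^{q-2}\,\partial_ew_a\,\partial_fw_a-\frac{\partial_eN\,\partial_fN}{N}\Big).
\end{align*}
By H\"older's inequality, $\sum_a(w_a)_+^{q-t}\le j^{t/q}N^{q-t}\le2^tN^{q-t}$ for $t=1,2$. Hence $|\partial_eN|\le1$ and $|\partial_e\partial_fN|\le2q/N\le8q/u$. For $P=(N-u/4)/\sqrt u$ the product rule gives
\[
|\partial_eP|\le2u^{-1/2},\qquad|\partial_e\partial_fP|\le(8q+2)u^{-3/2}\le9q\,u^{-3/2}.
\]
As $u\le2$, for all $e,f\in W$ we obtain $\partial_eF\ge1/4$ and $\partial_e\partial_fF\le-u^{-3/2}/8\le-1/32$. So on sets, the marginal values of items of $W$ are at least $1/(4m)$, and the second differences are at most $-1/(32m^2)$. Rounding to a multiple of $m^{-3}$ preserves these signs. Items outside $W$ have no effect, and $F(\emptyset)=0$. Thus $F^{\cT}$ is a submodular valuation.

For the upper bound, note that $\sqrt u-1/n\le\sqrt{y(W)}$. If no clause is active then $P=0$. Otherwise $P\le\sqrt u\le\sqrt{2Y(S)}$, and so $P/(72q)\le\sqrt{Y(S)}$.

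For the lower bound, let $T$ attain $Y(S)$. By monotonicity we may replace $S$ with $S\cap T$, so that $y(T)=y(W)=Y(S)$. If $Y(S)<7/n^2$, the lower bound is negative. Otherwise $y(T)\ge7u/8$, so $N\ge3u/8$ and $F\ge(1+\beta)\sqrt u-1/n$. Rounding loses less than $1/n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:submodular}]
Let $\alpha$ be the approximation ratio. For a tuple $\mathbf W=(W_1,\ldots,W_n)$, let $g^{\mathbf W}$ be the profile $g_i^{\mathbf W}(S)=\sqrt{|S\cap W_i|/m}$. Put
\[
z_t=\E\,h(g^{\mathbf W})/\sqrt n,
\]
where the $W_i$ are independent and contain each item independently with probability $p^t$. By Cauchy--Schwarz, $z_0\le1$.

\medskip\noindent{\bf Step I: Comparing consecutive scales.} Fix $\mathbf W$. By Lemmas~\ref{lem:admissible} and~\ref{lem:bump}, the functions $F^{\cT}/2$ form a table rule. We apply Theorem~\ref{thm:main} with $k=n$ and $\gamma=1/2$; its size condition holds because $p\ge1/n$. In a sparse allocation the numbers $Y(A_i)$ sum to at most $3p/2$, so their square roots sum to at most $\sqrt{3np/2}$. We can therefore take $g=g^{\mathbf W}/2$ and $Z=\frac12\sqrt{3np/2}$. For random clauses $\mathbf T=(T_1,\ldots,T_n)$, the theorem and the lower bound of Lemma~\ref{lem:bump} give
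\[
(1+\beta)\,\E h(g^{\mathbf T})-4\le\E h\big(F^{T_1},\ldots,F^{T_n}\big)\le h(g^{\mathbf W})+\sqrt{3np/2}+1 .
\]
If $\mathbf W$ has rate $p^t$ then $\mathbf T$ has rate $p^{t+1}$. Averaging over $\mathbf W$ and using $np\ge1$, we get $(1+\beta)z_{t+1}\le z_t+7\sqrt p$. By induction, for every $\ell$,
\begin{equation}\label{eq:levels}
z_\ell\le(1+\beta)^{-\ell}+7\sqrt p/\beta .
\end{equation}

\noindent{\bf Step II: Bounding the optimum.} Let $\ell=\lfloor(\log_2n)/b\rfloor$, so that $p^\ell\ge1/n$, and draw $\mathbf W$ with rate $p^\ell$. The valuations $v_i(S)=\min\{1,4n|S\cap W_i|/m\}$ are submodular and satisfy $g_i^{\mathbf W}\ge v_i/(2\sqrt n)$. Give each item to a uniformly random bidder whose set contains it, if there is one. Each bidder then receives each item independently with probability at least $1/(2n)$. By Chebyshev's inequality he receives at least $m/(4n)$ items with probability at least $1/2$. So $\E\,\OPT(v)\ge n/2$, and therefore $z_\ell\ge1/(4\alpha)$.

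Finally, $\beta\ell=\Omega(b)$ and $\log(1/\beta)=o(b)$. Both terms on the right of~\eqref{eq:levels} are thus $2^{-\Omega(b)}$. Hence $\alpha\ge2^{\Omega(b)}$, and $b=\Theta(\sqrt{\log n/\log\log n})$.
\end{proof}

\section*{Appendix}
\appendix

\section{Proof of Theorem~\ref{thm:main}}\label{apx:main}

Let $\theta$ and $D$ be as in Section~\ref{sec:tools}, and put
\[
\delta=\frac{\gamma}{12n},\qquad\kappa=\frac{\delta\theta^4}{4},\qquad L=\Big\lceil\frac{16n^2}{\kappa\gamma}\Big\rceil .
\]
Each of $n$, $1/\theta$ and $L$ is bounded by a fixed power of $n/(\gamma p^k)$, and $\ln D=O(\log(mC))$. So for a large enough constant $c$ the size condition implies $n\le m$ and
\begin{equation}\label{eq:sizes}
D^L\le\exp(m/n^4),\qquad2D^{4kL}\exp(-\theta^4m/8)\le1/m,\qquad56n^2L\le\gamma m .
\end{equation}

A \emph{record} of bidder $i$ is a list of clauses and vectors. We write it as $(\cT,\Phi)$, where $\cT$ is the table of its clauses and $\Phi$ is the list of its vectors. The record is \emph{regular} if $\cT$ is admissible and $\Phi$ is incoherent. Its valuation is
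\[
u_i(\cT,\Phi)=\begin{cases}f_i^{\cT}+\delta\rho_\Phi&\text{if the record is regular,}\\0&\text{otherwise.}\end{cases}
\]
By Lemma~\ref{lem:probe} this valuation belongs to $\cC$ and takes values in $[0,2]$. A part of a regular record that contains a clause is regular, and its valuation is pointwise no larger.

We define random records for stages $t=0,\ldots,L$. At each stage the records of different bidders are independent.
\begin{itemize}
\item At stage $0$, each record consists of one random clause and no vectors.
\item Given the stage-$t$ records of all the bidders, the \emph{enriched} record of bidder $i$ is obtained by adding to $\Phi_i$ all his tests with respect to the tables $\cT_1,\ldots,\cT_n$ (Definition~\ref{def:test}).
\item The stage-$(t+1)$ record of bidder $i$ is the concatenation of $D$ independent copies of his enriched stage-$t$ record, drawn independently for each $i$.
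\end{itemize}
Thus a stage-$t$ table consists of $D^t$ independent random clauses.

\begin{claim}\label{cl:regular}
Each record of stage $t\le L$, and each enriched record of stage $t<L$, is regular with probability at least $1-2/m$. The tables of stage $t<L$ are balanced with probability at least $1-1/m$.
\end{claim}

\begin{proof}
At stage $t$ there are at most $(2nD^t)^k\le D^{k(t+1)}$ selections. If a stage-$t$ record has $\phi_t$ vectors, then $\phi_{t+1}\le D(\phi_t+D^{k(t+1)})$. By induction, $\phi_t\le D^{(k+2)t}\le D^{2kL}$.

Consider all the random clauses drawn while generating one record of bidder $i$, including those drawn for other bidders at earlier stages. They are independent. Each vector in the record is $\one_{W_i}$ times the product of the centered indicators of a nonempty set of these clauses. Different entries use different sets. Indeed, distinct selections give distinct sets, each new test uses a clause of another bidder that is independent of the old record, and different copies use disjoint collections of clauses.

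For two different entries $\varphi,\varphi'$, some centered indicator therefore appears exactly once in $\varphi\varphi'$. So the numbers $\varphi(e)\varphi'(e)$ have mean zero. They are independent over $e$ and lie in $[-1,1]$. By Hoeffding's inequality,
\[
\Pr\big[\,|\langle\varphi,\varphi'\rangle|>\theta^2m/2\,\big]\le2\exp(-\theta^4m/8).
\]
By~\eqref{eq:sizes} and a union bound, the vectors are incoherent with probability at least $1-1/m$. The table has at most $\exp(m/n^4)$ clauses, so it is admissible with probability at least $1-1/m$. An enriched record is distributed as a part of a record of the next stage, so the same bounds apply to it.

Similarly, $\Pr[\xi_\sigma([m])>\theta m]\le\exp(-\theta^2m/2)$ for each of at most $D^{kL}$ selections $\sigma$. With~\eqref{eq:sizes}, this proves the statement about balance.
\end{proof}

Let $H_t$ be the expectation of $h$ on the stage-$t$ valuations. Then $0\le H_t\le2n$, and
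\[
H_0\ge\E\,h(f_1^{T_1},\ldots,f_n^{T_n}).
\]
Draw the stage-$t$ records and run the mechanism on their valuations, obtaining an allocation $A$. Let $\mathcal B_t$ be the event that $|\varphi(A_i)|>2\theta m$ for some bidder $i$ and some test $\varphi$ of $i$ with respect to the stage-$t$ tables.

\begin{claim}\label{cl:increment}
For every $t<L$, we have $H_{t+1}\ge H_t+\kappa\Pr[\mathcal B_t]-11n^2/m$.
\end{claim}

\begin{proof}
Let $u$ be the stage-$t$ profile and $u^+$ the enriched profile. Condition on the records, and suppose that all the enriched records are regular. Then $u_i^+\ge u_i$ for every $i$. On the event $\mathcal B_t$, some bidder has $u_i^+(A_i)\ge u_i(A_i)+\kappa$. The distribution of $A$ belongs to the range and attains $h(u)$. Therefore
\[
h(u^+)\ge\E_A\sum_iu_i^+(A_i)\ge h(u)+\kappa\Pr_A[\mathcal B_t].
\]
The right side is always at most $3n$. By Claim~\ref{cl:regular}, some enriched record is irregular with probability at most $2n/m$. Averaging gives
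\[
\E\,h(u^+)\ge H_t+\kappa\Pr[\mathcal B_t]-6n^2/m .
\]
Now apply Lemma~\ref{lem:hide} to the enriched records. Its hypothesis holds with $\pi=2/m$, because a regular record dominates its parts. It gives $H_{t+1}\ge\E\,h(u^+)-4n^2/m-1/m$, and the claim follows.
\end{proof}

Summing Claim~\ref{cl:increment} over $t<L$, we find a stage $t<L$ with
\begin{equation}\label{eq:stage}
\Pr[\mathcal B_t]\le\frac{2n}{\kappa L}+\frac{11n^2}{\kappa m}.
\end{equation}
The same claim gives $H_0\le H_t+11n^2L/m$.

It remains to bound $H_t$. Call an outcome of stage $t$ good if all the records are regular, the tables are balanced, and $\mathcal B_t$ does not occur. By Claim~\ref{cl:regular}, the outcome fails to be good with probability at most $\Pr[\mathcal B_t]+3n/m$. In a good outcome $A$ is sparse, by Lemma~\ref{lem:sparse}, and so
\[
\sum_iu_i(A_i)\le\sum_ig_i(A_i)+Z+3n\delta .
\]
In every outcome the welfare is at most $2n$. Given the records, the distribution of $A$ belongs to the range, so $\E\sum_ig_i(A_i)\le h(g)$. Hence
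\[
H_t\le h(g)+Z+3n\delta+2n\Pr[\mathcal B_t]+6n^2/m .
\]
We substitute~\eqref{eq:stage}, and use $3n\delta=\gamma/4$, $4n^2/(\kappa L)\le\gamma/4$ and $2n/\kappa\le L$. This yields
\[
H_0\le h(g)+Z+\frac\gamma2+\frac{28n^2L}{m}\le h(g)+Z+\gamma,
\]
where the last inequality follows from~\eqref{eq:sizes}. \qed

\section{Background: Mechanisms and Combinatorial Auctions}\label{apx:background}

\subsection{Mechanisms for Auctions}

A \emph{valuation} is a nondecreasing function $v:2^{[m]}\to[0,\infty)$ with $v(\emptyset)=0$. An \emph{allocation} is a tuple of pairwise disjoint bundles. We write $\OPT(v)$ for the largest welfare of an allocation.

\begin{definition}[MIDR mechanism]
A mechanism for a class $\cC$ is MIDR if there is a set $\cR$ of distributions over allocations such that, for every $v\in\cC^n$, the distribution of its output belongs to $\cR$ and has the largest expected welfare in $\cR$. Its approximation ratio is at most $\alpha$ if $h(v)\ge\OPT(v)/\alpha$ for every $v\in\cC^n$.
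\end{definition}

The range is arbitrary. In particular, it need not be convex, symmetric or efficiently described. Our lower bounds do not use the payments.

\subsection{Valuation Classes and the Complexity Model}

\begin{itemize}
\item \textbf{Submodular}: $v(S\cup T)+v(S\cap T)\le v(S)+v(T)$ for all $S,T$.
\item \textbf{XOS}: a pointwise maximum of additive valuations.
\item \textbf{Subadditive}: $v(S\cup T)\le v(S)+v(T)$ for all $S,T$.
\item \textbf{MPH-$r$}~\cite{FFI15}: a pointwise maximum of functions $S\mapsto\sum_{E\subset S}w_E$, where $w_E\ge0$, and $w_E=0$ unless $1\le|E|\le r$.
\end{itemize}
Submodular valuations are XOS~\cite{LLN06}. XOS coincides with MPH-$1$ and is contained in the other two classes. Each class is closed under addition, and hence under adding a submodular valuation, as Appendix~\ref{apx:main} requires.

Each bidder knows only his own valuation. The bidders communicate on a blackboard, with any number of rounds, public and private coins, and unlimited computation. The protocol outputs one allocation, and $C$ bounds the number of bits written. As usual, values are rational numbers with $\mathrm{poly}(m)$ bits. Every valuation on which our proofs run the mechanism has this form.

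\section{A Matching Mechanism}\label{apx:upper}

For completeness we describe the mechanism of~\cite{DFK10}. The use of such proxies for valuations with complements is due to Abraham, Babaioff, Dughmi and Roughgarden~\cite{ABDR12}.

\begin{theorem}[essentially \cite{DFK10}]
Let $\nu$ be the least integer with $\nu!\ge2m$, so that $\nu=O(\log m/\log\log m)$. There is an MIDR mechanism with polynomial communication whose ratio is at most $2\nu$ for subadditive valuations and at most $2\nu^r$ for MPH-$r$ valuations.
\end{theorem}

\begin{proof}
Let $v_i'(S)$ be the expected value of a subset of $S$ that keeps each item independently with probability $1/\nu$. Maximize $\sum_{i,S}x_{i,S}v_i'(S)$ over $x\ge0$, subject to total weight at most $1$ on every bidder and on every item. This linear program can be solved with polynomially many demand queries to the functions $v_i'$~\cite{NS06}.

Each bidder $i$ independently draws a set $S_i$, which equals $S$ with probability $x_{i,S}$ and is empty with the remaining probability. Call him clear if every item of $S_i$ lies in fewer than $\nu$ of the other sets. A fixed item lies in $\nu$ or more other sets with probability at most $1/\nu!$. So given $S_i=S$, he is clear with some probability $a_{i,S}\ge1/2$, which is determined by $x$. A clear bidder is retained with probability $1/(2a_{i,S})$. Each item lies in the sets of at most $\nu$ retained bidders. Independently for each item, give it to each of them with probability exactly $1/\nu$.

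Bidder $i$ then receives a $(1/\nu)$-random subset of $S$ with probability exactly $x_{i,S}/2$. For every profile, the expected welfare of this rounding is half the proxy objective at $x$. So the mechanism is MIDR over the roundings of all feasible $x$. For subadditive $v_i$ we have $v_i'\ge v_i/\nu$, by splitting $S$ at random into $\nu$ parts. For MPH-$r$ we have $v_i'\ge v_i/\nu^r$, since each set $E$ survives with probability at least $\nu^{-r}$.
\end{proof}

Giving all the items to the bidder who values them most is MIDR and has ratio at most $n$. Together with Theorems~\ref{thm:xos} and~\ref{thm:mph}, this proves the tight bounds stated in the introduction.

\section{Open Questions}

\noindent{\bf General truthful-in-expectation mechanisms.} Is a constant ratio possible without the MIDR property? Our proof uses the fact that the welfare of an MIDR mechanism cannot fall when valuations rise. Sequential posted-price mechanisms lack this property, so a general lower bound needs a further idea.

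\medskip\noindent{\bf Submodular valuations.} The optimal MIDR ratio lies between $2^{(\log\log m)^{1/2-o(1)}}$ and $O(\log m/\log\log m)$. Our argument gains only a factor $1+\beta$ at each scale. Can a mechanism exploit this by offering slightly better terms to bidders who accept more thinly spread lotteries?

\medskip\noindent{\bf Larger communication.} With $2^{\tau}$ bits, where $\log m\le\tau\le m$, Theorem~\ref{thm:xos} gives a lower bound of order $\log(m/\tau)/\log\log(m/\tau)$ for XOS bidders. Is this tight when $\tau=m^{1-o(1)}$?

\end{document}
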